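\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\O{{\mathcal O}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\G{{\mathbb G}}
\def\cA{{\mathcal A}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\m{{\mathfrak m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

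\begin{document}

\title{Equidistribution of root numbers over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 11G10, 11G40, 14F20}

\begin{abstract}
Half of all elliptic curves over a global field, ordered by height, are
expected to have root number $-1$. We prove this over every global function
field of characteristic at least 5 with more than $1350^2$ constants.
Under similar explicit bounds we obtain the same for a general class of
families of abelian varieties, which includes hyperelliptic Jacobians of any
genus and elliptic surfaces with separable singular locus and a
multiplicative fibre.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a global function field $K$ with constant
field $\F_q$ of characteristic $p$. Its root number $w(A/K)=\pm1$ is the sign in
the functional equation of $L(A/K,s)$. It gives the parity of the analytic
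rank and, by a theorem of Trahan and Yasuda \cite{TY}, that of the
$\ell^\infty$-Selmer rank for every prime $\ell$. When $A$ runs over all
elliptic curves ordered by height, the two signs are conjectured to be equally
frequent. This is the source of the prediction that half of the curves have
rank 0 and half have rank 1.

The difficulty is already visible for $y^2=x^3+ax+b$ over $\F_q[t]$ with
squarefree discriminant $\Delta$. Up to a sign that depends only on the place at
infinity and on $\deg\Delta$, the root number is
$$
  \mu(\Delta)\Bigl(\frac{b}{\Delta}\Bigr),
$$
so one needs cancellation of the M\"obius function on the values of
$4a^3+27b^2$, twisted by a Jacobi symbol. Over $\Q$, twisting by $-1$ gives
equidistribution in a subfamily of positive density (Bhargava--Shankar
\cite{BS}). Helfgott \cite{Hel} has determined the average in one-parameter
families assuming conjectures of Chowla type, and unconditionally in low degree.
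Over function fields, equidistribution is known when $q\to\infty$ with the
height fixed; see Katz--Sarnak \cite{KS} and Feng--Landesman--Rains \cite{FLR}.
For fixed $q$, Sawin and Shusterman \cite{SS} have proved Chowla's conjecture
for separable polynomials in one variable when $q$ is large compared with $p^2$,
which excludes prime fields. Gou, Wang and Xu \cite{GWX} treat Landau's problems
for all odd $q>10^{200}$, and mention M\"obius cancellation on polynomials in
several variables as a possible extension.

In this paper $K$ is fixed and the height tends to infinity. We prove that the
root numbers of elliptic curves over $K$ are equidistributed whenever $p\ge5$
and $q>1350^2$, whatever the genus of $K$ (Corollary \ref{cases}). This is a
special case of a result on families of abelian varieties over weighted
projective spaces (Theorem \ref{main}), which also gives the function field form
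of Helfgott's theorem unconditionally for large $q$. The bound on $q$ depends
only on the weights and on the degree of the discriminant. Some bound is needed
for our method: for elliptic curves with $p\ge 5$ it leaves finitely many values
of $q$ open, and we do not treat $p=2,3$.

On a congruence class of equations of height $n$ with squarefree discriminant,
the root number is the trace function of a quadratic character $\cL$
(Lemma \ref{trace}). We show that $H^j(\cL)$ vanishes for $j$ up to a constant
multiple of $n$ (Proposition \ref{vanish}), and that its dimension is at most
exponential in $j$ beyond that range (Proposition \ref{betti}). As in \cite{SS},
the vanishing comes from splitting off a Kummer sheaf locally along the boundary.
Here this is done on a subvariety where many double zeros of the discriminant
have been imposed. The bound on Betti numbers follows the strategy of Wan and
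Zhang \cite{WZ}, weak Lefschetz followed by a deformation, except that we deform
to characteristic 0 and then use a theorem of Dimca and Papadima \cite{DP}.

\section{Notation}

Throughout, $q$ is odd, $k=\bar\F_q$, and $K$ is the function field of a smooth
projective geometrically connected curve $C/\F_q$ of genus $g$. For a divisor $E$
we write $H^0(E)$ for its Riemann--Roch space.

Fix $m\ge2$ and positive integers $r_1\le\dots\le r_m$, and let $\G_m$ act on
$\A^m$ by $\lambda\cdot x=(\lambda^{r_i}x_i)_i$. Let $F\in K[x_1,\dots,x_m]$ be
homogeneous of weight $\delta\ge2$ for this action and squarefree over $\bar K$.
Write $e$ for its degree in the usual sense, and $X=\{F\ne0\}\subset\A^m_K$.

Let $\cA\to X$ be an abelian scheme with $\cA_{\lambda\cdot x}\cong\cA_x$ for all
$x\in X(K)$ and $\lambda\in K^*$. We assume that its rational 2-adic Tate module $V$ is
tamely ramified along every component of $F=0$. A generator of tame inertia along
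such a component acts quasi-unipotently, with Jordan blocks of size at most 2 and
with characteristic polynomial in $\Q[T]$ (\cite{SGA7}, Exp.~IX, \S\S3--4). The
number of unipotent blocks of size 2 is the \emph{toric rank} of the component.
If $\cA$ is semistable there, tameness is automatic and this is the dimension of
the toric part of the reduction.

The \emph{height} of $x\in X(K)$ is the degree of the smallest divisor $E(x)$ such
that $x_i\in H^0(r_iE(x))$ for all $i$. It depends only on the $K^*$-orbit of $x$.

Fix a separating element $t\in K$, with polar divisor $t_\infty$. We represent the
classes in $\Pic C$ by divisors $E=E_0+n't_\infty$, with $E_0$ in a fixed finite
set. By Bertini's theorem, there is a differential $\omega$ on $C_k$ with only
simple zeros and simple poles, and with at least three poles; fix one. The letter
$S$ denotes a finite set of places, or the corresponding reduced divisor, large
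enough that
\begin{itemize}
\item $S$ contains the supports of $t_\infty$, of the $E_0$ and of
  $\mathop{\rm div}\omega$ (so $\deg S>2g$);
\item $F=F_1\cdots F_l$ with $F_i\in R[x]$ irreducible over $K$, where
  $R=\O(C\setminus S)$;
\item the reduction of $F$ at every $P\notin S$ is nonzero and squarefree over $k$;
\item $\cA$ extends to an abelian scheme over $\{F\ne0\}\subset\A^m_R$.
\end{itemize}

The remaining symbols are collected below.

\smallskip
\begin{tabular}{ll}
 $X_n$ & the set of $K^*$-orbits of height $n$ in $X(K)$\\
 $E$ & one of the chosen divisors, of degree $n$\\
 $H(E)$ & $=\bigoplus_i H^0(r_iE)$\\
 $\pi_v$ & an element of $K$ which is a uniformiser at $v$\\
 $f^{(v)}$ & $=\pi_v^{\ord_vE}\cdot f\in\O_v^m$, for $f\in H(E)$\\
 $s_0$ & a bound for the pole orders on $S$ of the coefficients of $F$\\
 $D$ & $=\{F=0\}\subset\A^m_R$\\
 $D^\circ$ & the locus where $D$ is smooth over $\F_q$\\
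 $Q$ & $=25\,m\,e^2\delta/r_1$\\
 $O(1)$ & a quantity bounded independently of $n$
\end{tabular}

\smallskip
The squarefree sieve lets us ignore repeated factors of $F(f)$ outside $S$.

\begin{lemma}
\label{sieve}
Let $\eta>0$. If $S$ is large enough, then for large $n$ at most $\eta\,\#H(E)$
elements $f\in H(E)$ have $\ord_PF(f)\ge2$ for some $P\notin S$.
\end{lemma}

\begin{proof}
Poonen (\cite{Poo}, Lemma 7.1) proves the following for a squarefree polynomial
$G$ over $\F_q(t)$ with coefficients in $\F_q[t]$: in boxes all of whose sides
tend to infinity, the upper density of the points where $G$ is divisible by the
square of a prime of norm at least $M$ tends to 0 as $M\to\infty$.

Choose a basis $(e_j)$ of $K/\F_q(t)$ whose $\F_q[t]$-span contains all the
$H^0(r_iE)$, and write $f_i=\sum_jx_{ij}e_j$. Then $H(E)$ lies in a box
$\deg x_{ij}\le r_in'+O(1)$, with bounded index by Riemann--Roch. Let $G(x)$ be the
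norm of $F(f)$ to $\F_q(t)$, with denominators cleared. Over $\bar K$, after a linear
change of variables, $G$ is a product of conjugates of $F$ in disjoint sets of
variables, so it is squarefree. If $\deg P$ is large and $\ord_PF(f)\ge2$, then the
square of the prime below $P$ divides $G(x)$.
\end{proof}

\section{The root number as a character}

At the places in $S$ we need no formula, only local constancy. The argument is
that of Kisin \cite{Kis}.

\begin{lemma}
\label{locconst}
For every place $v$, the function $x\mapsto w(\cA_x/K_v)$ is locally constant on
$X(K_v)$.
\end{lemma}

\begin{proof}
Let $\Lambda=\O_v[[z_1,\dots,z_m]][1/\pi_v]$, and map $\Spec\Lambda$ to $X$ by
$z\mapsto x+\pi_v^cz$. For large $c$, Hensel's lemma shows that $\cA[2]$ over
$\Lambda$ is pulled back from $K_v$. So over $\Lambda\otimes K'$, with
$K'=K_v(\cA_x[2])$, the monodromy of $V$ is a pro-2 group. By Abhyankar's lemma,
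Galois covers of $\Lambda\otimes K'$ of degree prime to $p$ come from $K'$. Hence the
kernel of $\pi_1(\Spec\Lambda)\to\Gal(K_v^{\rm sep}/K_v)$ acts trivially on $V$, and all
points $z\in(\pi_v\O_v)^m$ give the same Galois representation.
\end{proof}

By Abhyankar's lemma again, the monodromy of $V$ around a geometric point of
$D^\circ$ factors through the tame inertia group of the divisor, and it is unchanged
on restriction to a trait that meets $D$ transversally there. On the part of $V$
where it is unipotent, its logarithm has square zero. The image of this logarithm,
Tate twisted by $-1$, forms a lisse sheaf $\cT$ on $D^\circ$, whose rank on $F_i=0$ is
the toric rank. At a generic point, $\cT$ comes from the lattice of
inertia-invariant cocharacters of the torus in the semistable reduction
(\cite{SGA7}, Exp.~IX). So $\det\cT$ has order at most 2.

The next formula is essentially due to Rohrlich \cite{Roh}; see Bisatt \cite{Bis}
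for explicit tame root numbers in any dimension.

\begin{proposition}
\label{tame}
There are signs $c_1,\dots,c_l$ with the following property. If $P\notin S$ and
$x\in\O_P^m$ satisfy $\ord_PF(x)=\ord_PF_i(x)=1$, then $x(P)\in D^\circ$ and
$$
  w(\cA_x/K_P)=c_i^{\deg P}\,\det(-\Frob_P\mid\cT_{x(P)}).
$$
\end{proposition}

\begin{proof}
As $F(x)$ is a uniformiser, $x$ meets $D$ transversally at a point of $D^\circ$. The
part of $V_x$ on which inertia is unipotent is, after Frobenius
semisimplification and normalisation, the sum of an unramified representation and
$\cT_{x(P)}\otimes{\rm sp}(2)$. Its root number is the determinant in the statement.

The complementary part has the same root number as its underlying Weil
representation $\rho$, which we semisimplify and normalise to be symplectic. This
$\rho$ is tame, has no inertia invariants, and its restriction to the inertia group
$I$ is given by a polynomial in $\Q[T]$ that depends only on $i$. Write
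$$
  \rho=\theta\oplus\theta^*\oplus\rho_1\oplus\dots\oplus\rho_h,
$$
with the $\rho_j$ distinct, irreducible and symplectic. Each $\rho_j$ is induced from
a tame character $\chi$ of an unramified extension of even degree, and $\chi$
restricts to the unramified quadratic character on the subfield of index 2. So
$\chi(\pi_P)=-1$, and $\rho_j$ is determined by $\rho_j|_I$. Thus the $\rho_j$
correspond to the self-dual Frobenius orbits of length greater than 1 that occur
in $\rho|_I$ with odd multiplicity. Also $w(\theta\oplus\theta^*)=\det\theta(-1)$
depends only on $(\theta\oplus\theta^*)|_I$. Therefore $w(\rho)$ depends only on $K_P$
and $\rho|_I$.

The same description produces a symplectic representation $\rho_0$ over
$\F_q((z))$ with this inertial type, since the characteristic polynomial is rational
and has even degree. We may replace $\rho$ by the restriction of $\rho_0$ to the
unramified extension of degree $\deg P$. The conductor exponent of $\rho_0$ equals
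its dimension, so it is even. Inductivity in degree 0 and the formula for
unramified twists (\cite{Tat}, \S3.4) now give $w(\rho)=w(\rho_0)^{\deg P}$.
\end{proof}

Fix an integer $s$. A \emph{class} in $H(E)$ is given by prescribing $f^{(v)}$ modulo
$\pi_v^s$ for all $v\in S$. For large $n$ all residues occur, and a class is an
affine space
$$
  \Omega=f_0+H_0,\qquad H_0=\bigoplus\nolimits_iH^0(r_iE-sS),
$$
of dimension $N$, say. Put $\nu_v=\ord_vF(f_0^{(v)})$, and call $\Omega$
\emph{admissible} if $\nu_v+s_0+2\le s$ for all $v\in S$. In that case set
$$
  E'=\delta E-\sum\nolimits_{v\in S}\nu_v\,v,\qquad d=\deg E'=\delta n+O(1).
$$
For every $f\in\Omega(k)$ we then have
\begin{equation}
\label{cong}
  F(f)\in H^0(E'),\qquad F(f)-F(f_0)\in H^0(E'-2S),
\end{equation}
and the $d$ zeros of the section $F(f)$ of $\O(E')$ lie outside $S$.

Let $Z\subset\Omega\times C$ be the scheme of these zeros. It has a finite flat
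projection $\pr\colon Z\to\Omega$ and an evaluation map $\ev\colon Z\to D$. Let
$U\subset\Omega$ be the open set where all the zeros are simple. Over $U$ the map
$\pr$ is \'etale and $\ev$ lands in $D^\circ$, so
$$
  \cL=\det(\pr_*\ev^*\cT)
$$
is a lisse $\Q_2$-sheaf of rank one on $U$, with monodromy in $\{\pm1\}$.

\begin{lemma}
\label{trace}
On $U(\F_q)$, up to a sign independent of $f$,
$$
  w(\cA_f/K)=\pm\tr(\Frob_f\mid\cL)\prod\nolimits_{v\in S}w(\cA_f/K_v).
$$
\end{lemma}

\begin{proof}
The places outside $S$ that are not zeros of $F(f)$ have good reduction. For the
others apply Proposition \ref{tame}. The product of the determinants is
$\det(-\Frob_f\mid\pr_*\ev^*\cT)$. The rank of this sheaf and the number of zeros of
each $F_i(f)$ outside $S$ are constant, as $U$ is connected.
\end{proof}

\section{Equidistribution}

\begin{theorem}
\label{main}
Suppose that some component of $F=0$ has odd toric rank, and that
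$$
  q>Q^2=\bigl(25\,m\,e^2\delta/r_1\bigr)^2.
$$
Then
$$
  \lim_{n\to\infty}\frac1{\#X_n}\sum_{x\in X_n}w(\cA_x/K)=0.
$$
This remains true if the summand is multiplied by $\varphi(x)$, where $\varphi$ is a
bounded, locally constant, $\prod_vK_v^*$-invariant function on $\prod_vX(K_v)$, for
$v$ in a finite set of places.
\end{theorem}

\begin{proof}
Fix $S$ and $s$ for the moment, and let $\Omega$ be an admissible class. By
Proposition \ref{vanish} below, $H^j(U_k,\cL)=0$ for $j<\kappa$, where
$\kappa=r_1n/(4me)+O(1)$. For $j\ge\kappa$, Proposition \ref{betti} and the
inequality $j!\ge(j/\exp(1))^j$ give
$$
  \dim H^j(U_k,\cL)\le
  \Bigl(\exp(1)\,e\,\bigl(8me\delta/r_1+2+o(1)\bigr)\Bigr)^j\le Q^j
$$
for large $n$, because $me\delta/r_1\ge2$ and $9\exp(1)<25$. By the trace formula,
Poincar\'e duality and Deligne's bound on weights \cite{Del},
\begin{equation}
\label{saving}
  \Bigl|\sum_{f\in U(\F_q)}\tr(\Frob_f\mid\cL)\Bigr|
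  \le q^N\sum_{j\ge\kappa}\Bigl(\frac Q{\sqrt q}\Bigr)^j=o(q^N).
\end{equation}

Call $f\in H(E)$ \emph{primitive} if $f\notin H(E-P)$ for every place $P$. If this
fails at some $P\notin S$, then $\ord_PF(f)\ge\delta\ge2$. So, by Lemma \ref{sieve},
the primitive elements have density
$\prod_P(1-q^{-(r_1+\dots+r_m)\deg P})>0$. Every orbit in $X_n$ with nonzero
coordinates is represented by primitive elements of exactly one $H(E)$, and by the
same number of them. The remaining orbits are negligible. It is therefore enough
to show that the sum of $\varphi(f)w(\cA_f/K)$ over primitive $f\in H(E)\cap X(K)$ is
$o(\#H(E))$.

Let $\eta>0$, and choose $S$ as in Lemma \ref{sieve}, containing the places involved
in $\varphi$. The set $F=0$ has measure zero in $\O_v^m$. So by Lemma \ref{locconst} we
can choose $s$, independently of $E$, such that all but a proportion $\eta$ of the
classes have the following properties: they are admissible, and $\varphi$, the local
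root numbers on $S$ and primitivity at the places of $S$ are constant on them. In
such a class either all or none of the points of $U(\F_q)$ are primitive, and their
contribution is $o(q^N)$ by Lemma \ref{trace} and \eqref{saving}. The number of
classes is independent of $n$, and at most $2\eta\,\#H(E)$ elements have been left
out. Now let $\eta\to0$.
\end{proof}

\begin{corollary}
\label{cases}
In each of the following families over $K$, the proportion of members of height $n$
with root number $-1$ tends to $1/2$ as $n\to\infty$. So does the proportion with
odd $\ell^\infty$-Selmer rank, for any prime $\ell$.
\begin{itemize}
\item[(a)] All elliptic curves, if $p\ge5$ and $q>1350^2$. The height is $1/12$ of the
degree of the minimal discriminant.
\item[(b)] The Jacobians of the curves $y^2=x^{2h+1}+a_1x^{2h}+\dots+a_{2h+1}$ of genus
$h\ge1$, with $a_i$ of weight $2i$, if $p\ge3$ and $q>\bigl(800\,h^3(2h+1)^2\bigr)^2$.
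\item[(c)] The smooth fibres over $\PP^1(K)$ of an elliptic surface over $\PP^1_K$ with
$e$ singular geometric fibres, all lying over separable points and at least one of
them multiplicative, if $p\ge5$ and $q>2500\,e^6$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) Take $y^2=x^3+ax+b$ with weights $(4,6)$ and $F=4a^3+27b^2$. The orbits in $X(K)$
are the isomorphism classes of elliptic curves. The reduction along $F=0$ is
multiplicative, and $Q=25\cdot2\cdot9\cdot3=1350$.

(b) Let $F$ be the discriminant. It is absolutely irreducible as $p\ne2$, and $e=4h$,
$\delta=4h(2h+1)$. At its generic point the curve is irreducible with one node, so the
Jacobian is semistable of toric rank 1.

(c) Take weights $(1,1)$, and let $F$ be the binary form with a simple zero at each
singular fibre. The monodromy is tame as $p\ge5$. It is nontrivial, so $\delta=e\ge2$.
Here $Q=50e^3$.

The assertion on Selmer ranks follows from \cite{TY}.
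\end{proof}

\begin{remark}
The assumption on the toric rank cannot be removed, as $\cA\times\cA$ shows. Nor is it
enough for $F$ to be squarefree over $K$. For every odd $q$, Conrad, Conrad and
Helfgott \cite{CCH} construct elliptic surfaces over $\F_q(t)$ with multiplicative
fibres over inseparable points and with constant root number.
\end{remark}

\section{Cohomology in low degrees}

From now on we work over $k$, the class $\Omega$ is admissible, and $n$ is large. In this
section we assume that the component $F_1=0$ has odd toric rank.

We pass to the cone over $\Omega$. Let $W=\A^1\times H_0$, and to $(\epsilon,h)\in W$
attach
$$
  f=\epsilon\cdot f_0+h,\qquad\sigma=F(f).
$$
The group $\G_m$ acts on $W$ with weight 1 on $\epsilon$ and weight $r_i$ on $h_i$. For
$\epsilon\ne0$ we have $\epsilon^{-1}\cdot f\in\Omega$. So $\sigma\in H^0(E')$ on a dense
subset of $W$, hence everywhere, and we view $\sigma$ as a section of $\O(E')$. The open set
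$$
  \tilde U=\{\epsilon\ne0,\ \sigma\text{ has only simple zeros}\}
$$
is isomorphic to $\G_m\times U$. Pull $\cL$ back to it, and let $\cK$ be the derived
direct image of this sheaf under $\tilde U\hookrightarrow W$.

Put $b=r_1n-s\deg S-2g$. Then every effective divisor of degree at most $b+1$ imposes
independent conditions on each $H^0(r_iE-sS)$. Call a point of $W$ \emph{degenerate} if
$\sigma=0$, or if the multiple zeros of $\sigma$ have total multiplicity greater than $b$.

\begin{proposition}
\label{vanish}
We have $H^j(U,\cL)=0$ for $j<\kappa$, where $\kappa=r_1n/(4me)+O(1)$.
\end{proposition}

\begin{proof}
By Lemma \ref{codim} below, there is an integer $\kappa$ of this size such that the
degenerate locus has codimension at least $2m\kappa$. Note that $3\kappa\le b$.

Choose distinct points $P_1,\dots,P_\kappa$ of $C\setminus S$. As $m\ge2$ and $F$ is
squarefree modulo $P_i$, there is a nonzero point of $F_1=0$ above $P_i$ at which some
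$\partial F/\partial x_j$ does not vanish. Lift it to a solution
$\xi_i\in(\O_{P_i}/\m^2)^m$ of $F\equiv0\bmod\m^2$. Let $W'\subset W\times\A^\kappa$ be
defined by the $2m\kappa$ equations
$$
  f\equiv\lambda_i\cdot\xi_i\bmod\m_{P_i}^2\qquad(1\le i\le\kappa).
$$
The projection $\rho\colon W'\to W$ is finite, since $\xi_i(P_i)\ne0$. Expand $f$ in a
local parameter at $P_i$, and let $f_{[i]}\in\A^m$ be the coefficient of its square.
Because $3\kappa\le b$, the map
$$
  (\lambda_i,f_{[i]})_i\colon W'\longrightarrow(\A^{m+1})^\kappa
$$
is smooth and surjective, and $\dim W'=\dim W+\kappa-2m\kappa$.

On $W'$ the section $\sigma$ vanishes at least doubly at each $P_i$. When
$(\lambda_i,f_{[i]})$ avoids a proper closed subset of $\A^{m+1}$, we have
$\lambda_i\ne0$ and the order of vanishing at $P_i$ is exactly 2. If this happens for a
single $i$ at a nondegenerate point, the stalk of $\cK$ there is zero by
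Lemma \ref{node}. The locus where it happens for no $i$ has codimension at least
$\kappa$ in $W'$. The preimage of the degenerate locus has dimension at most
$\dim W-2m\kappa=\dim W'-\kappa$. Hence
$$
  \dim\mathop{\rm Supp}\rho^*\cK\le\dim W'-\kappa.
$$

For the perverse $t$-structure $\cK$ lies in degrees $\ge\dim W$, and its pullback to
$W\times\A^\kappa$ lies in degrees $\ge\dim W+\kappa$. Restriction to the zero set of one
function lowers such a bound by at most 1 (\cite{BBD}, 4.1.10). So $\rho^*\cK$ lies in
perverse degrees $\ge\dim W'$. In view of the dimension of its support, all its stalks
vanish in degrees less than $\kappa$.

The origin of $W$ lies in $\rho(W')$. Since $\cK$ is $\G_m$-equivariant and the weights
are positive, its stalk at the origin is its global cohomology \cite{Spr}:
$$
  \cK_0=R\Gamma(W,\cK)=R\Gamma(\G_m,\Q_2)\otimes R\Gamma(U,\cL).
$$
The result follows.
\end{proof}

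\begin{lemma}
\label{codim}
The degenerate locus has codimension at least $b/(2e)-O(1)$ in $W$.
\end{lemma}

\begin{proof}
Let $G$ be a polynomial of degree at most $e$ over $k[[\pi]]$ with nonzero reduction. Then
the solutions of $G(y)\equiv0\bmod\pi^\mu$ have codimension at least $\mu/e$ in
$(k[[\pi]]/\pi^\mu)^m$. Indeed, after a linear change of variables over $k$ we may
assume that $G$, as a polynomial in $y_1$, has a unit coefficient for all values of the
other variables. Then $y_1-\alpha$ has valuation at least $\mu/e$ for one of its roots
$\alpha$.

At a degenerate point, $\sigma$ vanishes on a divisor $\sum\mu_iP_i$ of degree $b-1$ or
$b$ with all $\mu_i\ge2$. Fix $\epsilon$ and this divisor. The jets of $h$ at the
different $P_i$ are independent, so the codimensions of the conditions add up.

If $P_i\notin S$, the codimension is at least $\mu_i/e$. It is also at least 2: the value
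$f(P_i)$ is either a singular point of the reduced hypersurface $F\bmod P_i$, or a smooth
point, in which case the first derivative of $f$ satisfies a nontrivial linear
condition. When $P_i$ is allowed to move, the codimension is still at least
$$
  \max(2,\mu_i/e)-1\ge\mu_i/(2e).
$$

If $P_i$ lies over $v\in S$, then $\sigma$ is locally
$\pi_v^{-\nu_v}F(\epsilon\cdot f_0^{(v)}+\pi_v^sy)$, where $y$ is the local expression
of $h$. The part of top degree in $y$ does not involve $\epsilon$ or $f_0$. So this
polynomial has content of bounded valuation, and the codimension is at least
$\mu_i/e-O(1)$. Summing over $i$ proves the lemma.
\end{proof}

\begin{lemma}
\label{node}
Let $u\in W$ be nondegenerate. Suppose that $\sigma$ has a zero of order exactly 2 at
some $P\notin S$, that $F_1$ vanishes at $f(P)$, and that some $\partial F/\partial x_i$
does not. Then $\cK_u=0$.
\end{lemma}

\begin{proof}
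Let $B_0$ be the divisor of the other multiple zeros of $\sigma$, with their
multiplicities; it has degree $b'\le b$. Consider
$$
  Y=\{(u',B)\in W\times\Sym^{b'}C:\ \sigma(u')\text{ vanishes on }B\}.
$$
The map $Y\to W$ is \'etale at $(u,B_0)$, because $B_0$ is disjoint from the remaining
zeros. Near this point the complement of $\tilde U$ is the union of three sets:
$\epsilon=0$, the locus where $B$ is not reduced, and $y=0$, where $y$ is the
discriminant of the two zeros close to $P$.

The spaces $H^0(r_iE-sS-B)$ form a vector bundle on $\Sym^{b'}C$. Choose a section
$\beta(B)$ of it near $B_0$ with $\beta(B_0)(P)\ne0$. Adding $z\beta(B)$ to $h_i$ changes
$\sigma$ by $\beta(B)$ times an element of $H^0((\delta-r_i)E+s_0S)$. By admissibility
this product lies in $H^0(E'-B)$. We therefore get an action of $\G_a$ on an open
subset of $Y$, which fixes both $\epsilon$ and $B$.

To first order in $z$, the value of $\sigma$ at $P$ changes by
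$z\beta\,\partial F/\partial x_i$, which is nonzero there. As $p\ne2$, it follows that
$\partial y/\partial z\ne0$. So $Y_0=\{y=0\}$ is smooth at our point, and the action map
$\A^1\times Y_0\to Y$ is \'etale there. Locally it pulls $\tilde U$ back to
$\G_m\times Y_0^\circ$, where $Y_0^\circ\subset Y_0$ is the open set on which
$\epsilon\ne0$ and $B$ is reduced.

At a point of $Y_0^\circ$ close to $u$, the element $\epsilon^{-1}\cdot f$ of $\Omega$ has
one double zero. Its other zeros are simple, and all of them map to $D^\circ$, so
$\ev^*\cT$ is lisse near all of them. The monodromy around $z=0$ swaps the two zeros that
collide. Thus it acts on $\pr_*\ev^*\cT$ by interchanging two copies of a stalk of $\cT$
of odd dimension, and it acts on $\cL$ by $-1$.

Let $\cL_\chi$ be the quadratic Kummer sheaf in the variable $z$. Then
$\cL\otimes\cL_\chi$ is a quadratic character that extends across $z=0$. By local
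acyclicity of $\A^1\times Y_0\to Y_0$, it is \'etale locally at our point the pullback of
a sheaf $\cL'$ on $Y_0^\circ$. So locally $\cL\cong\cL_\chi\boxtimes\cL'$. The derived
direct image of $\cL_\chi$ on $\A^1$ has zero stalk at $z=0$, and the K\"unneth formula
gives $\cK_u=0$.
\end{proof}

\section{Bounding the Betti numbers}

The variety $U$ is affine of dimension $N$, so it has no cohomology above degree $N$. It
is the complement of a hypersurface of degree linear in $n$, and a direct application of
B\'ezout's theorem would give a bound of the shape $O(n)^j$. We need to gain a factor of
$j!$. For this we use equations of bounded degree in $O(n)$ auxiliary unknowns;
low-degree descriptions of squarefree polynomials are also used in \cite{GWX}.

\begin{proposition}
\label{betti}
For $1\le j\le N$,
$$
  \dim H^j(U,\cL)\le\frac{\bigl(e\,(2d+2j+4\deg S+1)\bigr)^j}{j!}\>.
$$
\end{proposition}

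\begin{proof}
\emph{Step 1: slicing.}
For a lisse sheaf on a smooth connected subvariety of affine space, restriction to a
general hyperplane section is injective on cohomology in degrees less than the
dimension of the variety (Deligne; see \cite{Kat}, 3.4.1). So we may replace $U$ by its
intersection $U_1$ with a general affine subspace $\A^j\subset\Omega$. The sheaf $\cL$ has
a lattice whose reduction modulo 2 is constant, so
$$
  \dim H^j(U,\cL)\le\dim H^j(U_1,\F_2).
$$
Let $y=(y_1,\dots,y_j)$ be coordinates on $\A^j$. By \eqref{cong}, $F(f)$ has the form
$\sigma=\sigma_0+\tau(y)$, where $\sigma_0\in H^0(E')$ has no zeros on $S$ and $\tau$ is a
polynomial map of degree at most $e$ with values in $H^0(E'-2S)$.

\emph{Step 2: lifting.}
Lift $C$ to a smooth proper curve over the Witt vectors of $k$. Lift the poles of $\omega$
to sections, and then lift $\omega$ itself. Its zeros are simple, so they lift to sections;
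lift the other points of $S$ arbitrarily. This lifts $E'$, and as the relevant groups $H^1$
vanish, we can lift $\sigma_0$ and the coefficients of $\tau$. We keep the same letters for
the lifts, and write $\partial u=du/\omega$. This derivation preserves the functions that
are regular outside $S$, and raises pole orders on $S$ by at most 2.

The zero scheme of $\sigma$ is finite flat over $\A^j$ and disjoint from $S$. The norm of
$\partial\sigma$ from it is a polynomial
$$
  G(y)=\prod\nolimits_{\sigma(P)=0}\partial\sigma(P),
$$
and $\cU=\{G\ne0\}$ is a smooth affine scheme with special fibre $U_1$. With coefficients in
$\F_2$, and $\eta$ the generic point of the base, there is a Gysin sequence
$$
  H^{j+1}(\cU_\eta)\longrightarrow H^j(U_1)\longrightarrow H^{j+2}(\cU).
$$
The last group is zero: by Gabber's affine Lefschetz theorem (\cite{ILO}, Exp.~XV), an
affine scheme of finite type and relative dimension $j$ over this strictly henselian trait
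has cohomological dimension at most $j+1$. The first group is
$H^1(I,H^j(\cU_{\bar\eta}))$, where $I$ is the inertia group, so its dimension is at most
that of $H^j(\cU_{\bar\eta})$. Embedding $\bar\eta$ in $\C$, we obtain
$$
  \dim H^j(U_1,\F_2)\le\dim H^j(\cU(\C),\F_2).
$$

\emph{Step 3: critical points.}
We now work over $\C$. Let $\tilde G$ be $y_0$ times the homogenisation of $G$, so that
$\cU=\{\tilde G\ne0\}\subset\PP^j$. By \cite{DP}, Thm.~1, the complement of a projective
hypersurface $\tilde G=0$ is obtained, up to homotopy, from a general hyperplane section by
attaching $\deg(\mathop{\rm grad}\tilde G)$ cells of dimension $j$. The hyperplane section
is affine of dimension $j-1$. So $\dim H^j(\cU(\C),\F_2)$ is at most the number of points in
a general fibre of the gradient map $\cU\to\PP^j$. By Euler's identity, the fibre over
$(\gamma_0:\dots:\gamma_j)$ is the finite set of $y\in\cU$ with
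\begin{equation}
\label{crit}
  (\gamma_0+\gamma_1y_1+\dots+\gamma_jy_j)\,\frac{\partial\log G}{\partial y_i}
  =(\deg G+1)\,\gamma_i\qquad(1\le i\le j).
\end{equation}

\emph{Step 4: counting them.}
Let $M=H^0(2E'+4S)$, of dimension $\mu\le2d+4\deg S+1$. For $y\in\cU$, define a linear form
on $M$ by
$$
  \theta_y(u)=\sum\nolimits_{\sigma(P)=0}\frac{u(P)}{\partial\sigma(P)^2}\>.
$$
Put $\tau_i=\partial\sigma/\partial y_i$. When $y_i$ varies, a zero of $\sigma$ moves along
the vector field $-(\tau_i/\partial\sigma)\,\partial$. Hence
\begin{equation}
\label{dlog}
  \frac{\partial\log G}{\partial y_i}
  =\theta_y\bigl(\partial\tau_i\cdot\partial\sigma-\tau_i\cdot\partial^2\sigma\bigr).
\end{equation}
The form $\theta=\theta_y$ satisfies
\begin{equation}
\label{linear}
\begin{array}{ll}
  \theta(u\,\sigma)=0 & \text{for }u\in H^0(E'+4S),\\[3pt]
  \theta(u\,\partial\sigma)=-\sum_{v\in S}\Res_v(u\,\omega/\sigma_0)
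    & \text{for }u\in H^0(E'+S).
\end{array}
\end{equation}
The second line is the residue theorem for $u\omega/\sigma$. This differential has at most
double poles on $S$, and $\sigma/\sigma_0\equiv1$ to second order there, so $\sigma$ may be
replaced by $\sigma_0$ in the residues on $S$.

As $\deg S>2g-2$, elements of $H^0(E'+S)$ take arbitrary values at the zeros of $\sigma$.
Therefore $M=\sigma H^0(E'+4S)+\partial\sigma\,H^0(E'+S)$, and $\theta_y$ is the only
solution of \eqref{linear}. Choose $\mu$ general linear combinations of these equations.
They still determine $\theta$ uniquely for $y$ near each of the finitely many solutions of
\eqref{crit}.

So every solution of \eqref{crit} gives an isolated solution $(y,\theta)$ of a system of
$\mu+j$ equations in $\A^j\times\A^\mu$. The $\mu$ equations from \eqref{linear} have
bidegree at most $(e,1)$. The $j$ equations obtained by substituting \eqref{dlog} in
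\eqref{crit} have bidegree at most $(2e,1)$. By B\'ezout's theorem on $\PP^j\times\PP^\mu$,
the number of isolated solutions is at most the coefficient of $z^j$ in
$(1+ez)^\mu(1+2ez)^j$. This coefficient is at most $(e\mu+2ej)^j/j!$, as required.
\end{proof}

\end{document}
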